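\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Sk}{\mathcal S}
\newcommand{\RT}{\mathrm{RT}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\SL}{\mathrm{SL}(2;\mathbb C)}
\newcommand{\PSL}{\mathrm{PSL}(2;\mathbb C)}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{\bf Growth rates of Reshetikhin-Turaev invariants\\ and volumes of representations}
\author{Claude}
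\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed oriented $3$-manifold whose Kauffman bracket skein module is finitely generated over $\Q[A^{\pm1}]$. We prove that the Reshetikhin-Turaev invariants of a generating set of links, at $q=e^{2\pi\ii/r}$, have an exponential growth rate, and that this rate is the volume of an $\SL$-representation of $\pi_1(M)$. For hyperbolic $M$ this gives the sharp upper bound in the Chen-Yang Volume Conjecture. Finite generation is conjectured for all irreducible non-Haken manifolds, and we verify it for all surgeries of large slope on two-bridge knots. The proof uses no saddle point approximation and no smallness of cone angles. It rests on an exact identity between the relative Turaev-Viro invariants at the levels $r$ and $r+2$.
\end{abstract}

\section{Introduction}

For a framed link $L$ in a closed connected oriented $3$-manifold $M$, let $\RT_r(M,L)$ be the $\mathrm{SO}(3)$ Reshetikhin-Turaev invariant at $q=e^{2\pi\ii/r}$. Throughout, $r$ varies over the odd integers. The real part of the Volume Conjecture of Chen and Yang reads as follows.

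\begin{conjecture}[\cite{CY}]\label{VC}
If $M$ is hyperbolic, then $\lim_{r\to\infty}\frac{4\pi}{r}\log|\RT_r(M)|=\Vol(M)$.
\end{conjecture}

The conjecture is known for the hyperbolic fillings of the figure-eight knot \cite{O,WY0}, for families of surgeries on twist knots \cite{CZ}, and for fillings of fundamental shadow link complements which are long or have large volume \cite{Sh,MWYY}. Wong and Yang \cite{WY} formulated asymptotic expansions of the relative invariants, and proved them for fundamental shadow link pairs and for ideal triangulations when the cone angles are small. Arguments of this kind need control of a potential function along a whole contour, which has been available only in explicit examples or close to the complete structure of a fundamental shadow link. For a general manifold, Detcherry and Kalfagianni \cite{DK} bounded the growth rate by a large universal multiple of the simplicial volume.

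Witten's analytic continuation of Chern-Simons theory \cite{Wi} suggests why the multiple should be $1$: the growth rate should be the volume of a flat $\SL$-connection, and no flat connection has more volume than $M$. Kalfagianni, Marasinghe and Wong \cite{KMW} recently showed that this principle fails for certain toroidal manifolds. In this paper we prove the principle whenever the skein module of $M$ is finitely generated.

\subsection{Growth rate of the Reshetikhin-Turaev invariants}

Let $\Sk(M)$ be the Kauffman bracket skein module of $M$ over $\Q[A^{\pm1}]$.

\begin{theorem}\label{main1}
Suppose $\Sk(M)$ is generated by finitely many framed links $L_1,\dots,L_k$. Then there is a representation $\rho:\pi_1(M)\to\SL$ such that
$$\lim_{r\to\infty}\frac{4\pi}{r}\log\max_{1\leqslant i\leqslant k}|\RT_r(M,L_i)|=\Vol(\rho).$$
\end{theorem}

\begin{theorem}\label{main2}
Suppose $M$ is hyperbolic and $\Sk(M)$ is finitely generated.
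\begin{enumerate}
\item[(1)] For every framed link $L$ in $M$, possibly empty,
$$\limsup_{r\to\infty}\frac{4\pi}{r}\log|\RT_r(M,L)|\leqslant\Vol(M).$$
\item[(2)] If $\mathrm H_1(M;\Z_2)=0$ and equality holds in (1) for one link, then Conjecture \ref{VC} is true for $M$. In that case, for every $L$ the ratio $\RT_r(M,L)/\RT_r(M)$ converges. Up to sign, its limit is the product of the traces of the components of $L$ under the holonomy of $M$ or its complex conjugate.
\end{enumerate}
\end{theorem}

Following a conjecture of Przytycki, Detcherry, Kalfagianni and Sikora \cite{DKS1,DKS2} conjectured that $\Sk(M)$ is finitely generated exactly when $M$ is irreducible and non-Haken. So the hypothesis is expected to hold for every closed hyperbolic non-Haken manifold. The next two statements assume nothing about skein modules.

\begin{corollary}\label{cor1}
For every two-bridge knot there is a constant $C$ such that the conclusions of Theorem \ref{main1}, and of Theorem \ref{main2} in the hyperbolic case, hold for all surgeries whose slope has absolute value greater than $C$.
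\end{corollary}

\begin{corollary}\label{cor2}
If $M$ is obtained by gluing two figure-eight knot exteriors along their boundaries, then $\Sk(M)$ is not finitely generated.
\end{corollary}

Indeed, by \cite[Theorem 1.2]{KMW} the growth rate of such an $M$ exceeds the volume of every representation. The same examples show that the hypothesis of Theorem \ref{main1} cannot simply be dropped.

\begin{remark}
These results fall short of Conjecture \ref{VC} in two ways. We do not prove the lower bound, that is, that $\rho$ is the holonomy representation. We also do not prove finite generation for all non-Haken manifolds.
\end{remark}

\subsection{Change of level}

We compare the level $r$ with the level $r+2$. In Section \ref{S3} we do this for one quantum $6j$-symbol, by means of an integral of double sine functions with periods $1$ and $1+\frac2r$. In Section \ref{S4} we deduce an exact linear identity between the relative Turaev-Viro invariants \cite{Y} of $M$ with many balls removed. In Section \ref{S5} we show that, in the limit, raising the level multiplies the invariants by a function on the character scheme whose modulus is the exponential of the volume. The removed balls supply free gluing parameters, which put every tetrahedron in general position at every representation, even the trivial one.

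The idea that neighboring levels are related by an integral of this type is suggested by the quantum modularity cocycle of Garoufalidis-Zagier \cite{GZ} and Garoufalidis-Wheeler \cite{GW}. Our integral is a relative of the $b$-$6j$ symbol (see \cite{LMSWY}), and its evaluation at equal periods follows the method of Garoufalidis-Kashaev \cite{GK}.

\section{Preliminaries}

The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{Skein modules and characters}

Put $q=A^2$ and $A_r=e^{\pi\ii/r}$. For a closed oriented $X$, the module $\Sk(X)$ is graded by $\mathrm H_1(X;\Z_2)$, and $\langle X,L\rangle_r=\RT_r(X,L)/\RT_r(S^3)$ is a linear functional on it with $A$ acting as $A_r$ \cite{BHMV}. This invariant is multiplicative under connected sum and is conjugated when the orientation is reversed.

Let $\mathcal O(X)$ be the coordinate ring of the $\SL$-character scheme of $X$. A spin structure identifies the specialization of $\Sk(X)\otimes\C$ at $A=1$ with $\mathcal O(X)$, sending a link to the product of the traces of its components up to sign \cite{Bu,PS,Ba}. Changing the spin structure does not change the underlying $\PSL$-characters.

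The volume $\Vol(\rho)$ of a representation depends only on its $\PSL$-character, and $\Vol(\bar\rho)=-\Vol(\rho)$. If $X$ is hyperbolic, then $\Vol(\rho)\leqslant\Vol(X)$, with equality only for the lifts of the holonomy \cite{Du}.

For a framed link $K$ with $m$ components and $n\in\mathbb N^m$, let $K_n$ be $K$ colored by the Chebyshev polynomials of the second kind of degrees $n_1,\dots,n_m$.

\begin{lemma}\label{height}
Let $\ell:\Sk(X)\otimes\Q(A)\to\Q(A)$ be linear and let $\vartheta>0$. There is a $C$ with the following property. If $N\geqslant|n|+2$ and $\ell(K_n)$ has no pole in the disc $|A-1|\leqslant\vartheta/N$, then $|\ell(K_n)|\leqslant N^{CN}$ on the disc $|A-1|\leqslant\vartheta/2N$.
\end{lemma}

\begin{proof}
The skein-valued sequence $K_n$ is $q$-holonomic \cite[Theorem 3.8]{Be}, and hence so is $\ell(K_n)$. We claim that every $q$-holonomic sequence in $\Q(A)$ can be written as $p_n/d_n$, where $p_n,d_n\in\Z[A]$ have degree at most $CN^2$ and $\ell^1$-norm at most $e^{CN}$, and $d_n$ vanishes at $1$ to order at most $CN$.

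We use induction on $m$. The sequence satisfies a recurrence in $n_1$ with coefficients in $\Z[A,A^{n_1},\dots,A^{n_m}]$, and its restrictions to affine hyperplanes are $q$-holonomic \cite{GL}. The two extreme coefficients vanish identically in $A$ only for $n$ in finitely many hyperplanes. Unless $n$ is covered by the induction hypothesis, the value at $n$ is therefore obtained from a bounded number of values that are covered, by at most $N$ steps of the recurrence. Each step multiplies and divides by Laurent polynomials of degree $O(N)$ and bounded $\ell^1$-norm. Such a polynomial has boundedly many terms, so if it is non-zero it vanishes at $1$ to bounded order. This proves the claim.

On the circle $|A-1|=\vartheta/N$ we have $|p_n|,|d_n|\leqslant e^{CN}$. The first non-zero Taylor coefficient of $d_n$ at $1$ is an integer, so by Jensen's formula the mean of $\log|d_n|$ on the circle is at least $-CN\log N$. Hence the mean of $\log^+|p_n/d_n|$ is at most $CN\log N$, and the Poisson formula finishes the proof.
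\end{proof}

\subsection{Quantum $6j$-symbols and Gram matrices}\label{S22}

Let $s(w)=2\sin\pi w$. For $h>0$ put $q=e^{\pi\ii h}$, $\{n\}=s(hn)$ and $\{n\}!=\{1\}\cdots\{n\}$. The level $r$ corresponds to $h=\frac2r$; for now $h$ is irrational. On $\C^6$, with standard basis $e_1,\dots,e_6$, consider the linear forms
\begin{gather*}
T_1=\tfrac{a_1+a_2+a_3}2,\quad T_2=\tfrac{a_1+a_5+a_6}2,\quad T_3=\tfrac{a_2+a_4+a_6}2,\quad T_4=\tfrac{a_3+a_4+a_5}2,\\
Q_1=\tfrac{a_1+a_2+a_4+a_5}2,\quad Q_2=\tfrac{a_1+a_3+a_4+a_6}2,\quad Q_3=\tfrac{a_2+a_3+a_5+a_6}2.
\end{gather*}
We call $a\in(2\Z)^6$ \emph{admissible} if all $Q_j-T_i\geqslant0$, and \emph{$r$-admissible} if in addition all $T_i\leqslant r-2$. Up to a product of factorials, the evaluation of the tetrahedral graph colored by $a$ is the Racah sum \cite{KL}
$$\mathsf R(a)=\sum_{z=\max T_i}^{\min Q_j}b(z),\qquad b(z)=\frac{(-1)^z\{z+1\}!}{\prod_i\{z-T_i\}!\prod_j\{Q_j-z\}!}.$$
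The degree of $b(z)$ in $q$ increases strictly with $z$, so $\mathsf R(a)\neq0$ for transcendental $q$.

Let $B$ be the exterior of the graph in $S^3$. For a link $\gamma\subset B$, let $\mathsf R_\gamma(a)$ be the evaluation of the graph together with $\gamma$, divided by the same product of factorials. The meridian of the $i$-th edge acts by $t_i=-q^{a_i+1}-q^{-a_i-1}$.

A representation of $\pi_1(B)$ is given by four matrices $g_1,\dots,g_4$, one for each region of the graph, the meridians being the $g_ig_j^{-1}$. The character variety is the double cover of the space $\C^6$ of meridian traces obtained by adjoining $\det(g_1,\dots,g_4)$, where the $g_i$ are regarded as vectors in $\C^4$. When the traces are $2\cos\pi x_i$, the square of this determinant is a constant times $\det\mathbb G(x)$, where $\mathbb G(x)$ is the Gram matrix with diagonal entries $1$ and other entries $\cos\pi x_i$. We will use two facts.
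\begin{enumerate}
\item[(B1)] At a point where all $\cos\pi x_i=-\frac13$, the function $\det\mathbb G$ vanishes and none of its six partial derivatives does.
\item[(B2)] $\Sk(B)\otimes\Q(A)$ has two generators over the polynomial ring in the meridians.
\end{enumerate}
For (B2), filter $\Sk(B)$ by the intersection number with three of the regions. The filtered pieces are free of finite rank. At $A=1$ each is spanned by its monomials in the meridians and in one curve of degree three, the latter occurring at most once, by the Fricke relation. The same then holds over $\Q(A)$.

Let $\mathcal K$ be the ring of rational functions of $q,q^{a_1},\dots,q^{a_6}$ without a pole along $q=1$. The meridians of the edges $1$ and $4$ both lie on the four-holed sphere separating these edges. Let $\gamma_k$ be the image of the second under the $k$-th power of the Dehn twist along the first. The three-term formula for curve operators (see \cite{MP}) is, for a suitable direction of the twist,
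\begin{equation}\label{rec}
\mathsf R_{\gamma_k}(a)=q^{k(2a_1+4)}N_+\mathsf R(a+2e_1)+N_0\mathsf R(a)+q^{-2ka_1}N_-\mathsf R(a-2e_1).
\end{equation}
Here $N_0\in\mathcal K$ is a rational function of $q,t_1,t_2,t_3,t_5,t_6$, and
$$N_+=\frac{\prod_{j\leqslant2,\,i\geqslant3}\{Q_j-T_i+1\}}{\{a_1+1\}\{a_1+2\}},\qquad N_-=\frac{\prod_{i\leqslant2}\{Q_3-T_i+1\}\{T_i+1\}}{\{a_1\}\{a_1+1\}}.$$
Put $\gamma=\gamma_1$ and $\mathbf R=(\mathsf R,\mathsf R_\gamma)^T$. Since $\mathsf R_{\gamma_0}=t_4\mathsf R$, the cases $k=0,1$ of (\ref{rec}) give $\mathbf J,\mathbf N\in\mathrm{GL}(2;\mathcal K)$ with
\begin{equation}\label{JN}
\mathbf R(a)=\mathbf J(a)\big(\mathsf R(a),\mathsf R(a+2e_1)\big)^T,\qquad \mathbf R(a+2e_1)=\mathbf N(a)\mathbf R(a).
\end{equation}
Let $\sigma$ replace $a_1$ by $-2-a_1$, and let
$$\delta(a)=\frac{\prod_{j\leqslant2,\,i\geqslant3}\{Q_j-T_i+1\}}{\prod_{i\leqslant2}\{Q_3-T_i\}\{T_i+2\}}.$$
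Then $N_-(\sigma a)\delta(a)=N_+(a)$ and $N_+(\sigma a)=\delta(a-2e_1)N_-(a)$, while $\sigma$ fixes $N_0$ and exchanges $q^{2a_1+4}$ with $q^{-2a_1}$. Therefore
\begin{equation}\label{Nsym}
\mathbf N(\sigma a-2e_1)^{-1}=\delta(a)\mathbf N(a).
\end{equation}

Now set $q=1$ and $q^{a_i}=e^{\pi\ii x_i}$. The curve operators become trace functions \cite{MP}. The eigenvalues of $\mathbf N$ are the roots $\lambda$ of
\begin{equation}\label{quad}
N_+\lambda+N_0+N_-\lambda^{-1}=t_4,
\end{equation}
and its eigenvectors are the vectors $(1,\gamma)^T$, where $\gamma=e^{2\pi\ii x_1}N_+\lambda+N_0+e^{-2\pi\ii x_1}N_-\lambda^{-1}$. These two values are generically distinct, and they are the values of the curve $\gamma$ at the two characters with meridian traces $2\cos\pi x_i$. In particular, the discriminant of $\mathbf N$ is $\det\mathbb G$ times a square.

\subsection{The double sine function}

Let $1\leqslant\tau\leqslant\frac{11}{10}$, $h=\tau-1$ and $\Lambda=\mathbb N+\tau\mathbb N$, where $0\in\mathbb N$. The reciprocal $E(w)$ of the Barnes double gamma function with periods $1,\tau$ is entire of order $2$, with zeros at $-\Lambda$, and is holomorphic in $\tau$. The double sine function $S(w)=E(1+\tau-w)/E(w)$ satisfies
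$$S(w+1)=s(w/\tau)S(w),\qquad S(w+\tau)=s(w)S(w),\qquad S(\tau)=\sqrt\tau.$$
Its asymptotics in a vertical strip \cite{Ru}, combined with these equations, give uniformly in $\tau$
\begin{equation}\label{Sasy}
\log|S(w)|=\tfrac\pi\tau\big(\re w-\tfrac{1+\tau}2\big)|\im w|+O(1+|\re w|)\qquad\text{for }|\im w|\geqslant1.
\end{equation}
In the same way, $|S(w)^{\pm1}|\leqslant e^{C(1+|w|)^2}d^{-C(1+|w|)}$ at distance at least $d\in(0,1]$ from the half-line containing the poles of $S^{\pm1}$.

Put $F(w)=S(\tau)/S(w+\tau)$. It has poles at $1+\Lambda$ and zeros at $-\tau-\Lambda$, and
\begin{equation}\label{Feq}
F(w+\tau)=-\frac{F(w)}{s(w+h)},\qquad F(w+1)=-\frac{F(w)}{s(w/\tau)},\qquad F(w)F(-h-w)=\tau.
\end{equation}
A prime on a quantity will mean that $h$ is replaced by $h/\tau$. If $h=\frac2r$, then $h/\tau=\frac2{r+2}$. By (\ref{Feq}) and induction, for irrational $\tau$ and $n,n'\geqslant0$,
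\begin{equation}\label{Ffac}
F(\tau n-n')=(-1)^{\frac{(n-n')(n-n'+1)}2}\,\frac{\{n'\}'!}{\{n\}!}.
\end{equation}
At $\tau=1$ we have $d\log F=-w\,d\log s(w)$. With $D$ the Bloch-Wigner dilogarithm, this integrates to
\begin{equation}\label{FD}
\log|F(w)|=-\re w\cdot\log|s(w)|-\tfrac1{2\pi}D\big(e^{2\pi\ii w}\big).
\end{equation}

\section{Change of level for the quantum $6j$-symbols}\label{S3}

\subsection{The kernel}

To $a,a'\in(2\Z)^6$ we attach the point
$$x=\tau a-a'.$$
Then $q^{a_i}=e^{\pi\ii x_i}$ and $q'^{a'_i}=e^{\pi\ii x_i/\tau}$. Through these formulas each $f\in\mathcal K$ defines two functions $f(x)$ and $f'(x)$ of $(x,\tau)$. Let $\sigma_i$ replace $x_i$ by $-x_i-2h$; it corresponds to $(a_i,a_i')\mapsto(-2-a_i,-2-a'_i)$.

Let $\mathcal H$ be the ring of functions that are holomorphic near $\C^6\times[1,\frac{11}{10}]$ and bounded on this set by $\exp(C(1+|x|)^{9/4})$ for some $C$. A $2\times2$ matrix $G$ over the fraction field of $\mathcal H$ is a \emph{kernel} if there is a non-zero $\Pi\in\mathcal H$ such that $\Pi G$ has entries in $\mathcal H$ and
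\begin{equation}\label{ker}
\Pi(x)\,\mathbf R'(a')=(\Pi G)(x)\,\mathbf R(a)
\end{equation}
for all irrational $\tau$ and all admissible $a,a'$.

Let $\omega(w)=E(w-10(1+\tau))E(-w-10(1+\tau))$. If $n,n'\in\Z$ and $\omega(\tau n-n')\neq0$, then $n$ and $n'$ are both greater than $10$ or both less than $-10$. Put
$$\Omega(x)=\prod_{i,j}\omega\big(Q_j(x)-T_i(x)\big)\prod_i\omega\big(T_i(x)\big)\in\mathcal H.$$
Since $\Pi$ may be multiplied by $\Omega$, it suffices to check (\ref{ker}) when all $Q_j-T_i>10$, for both $a$ and $a'$.

With $T_i,Q_j$ now evaluated at $x$, define
\begin{gather*}
\Psi(y)=\frac{F(y+h)}{\prod_iF(y-T_i)\prod_jF(Q_j-y)},\\
P_+(y)=s(y+2h)\prod_js(y-Q_j),\qquad P_-(y)=\prod_is(y+h-T_i).
\end{gather*}
By (\ref{Feq}),
\begin{equation}\label{Psi}
\Psi(y+\tau)P_+(y)=\Psi(y)P_-(y).
\end{equation}
At $\tau=1$ the equation $P_+(y)=P_-(y)$ is the critical point equation of the potential function $U$ of \cite[Section 2.3]{WY}, with $\alpha=\pi x$ and $\xi=\pi y$. It is quadratic in $e^{2\pi\ii y}$, with discriminant $16\det\mathbb G$. For a triple $f=(x_1,x_2,x_3)$ with half sum $T$, put
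$$\Delta_f=\frac{F(T-x_1)F(T-x_2)F(T-x_3)}{F(T+h)}.$$
By (\ref{Feq}), each of the three reflections sends $\Delta_f$ to $\tau^2/\Delta_f$.

\begin{theorem}\label{T6j}
There is a unique kernel $G$, and $\Pi$ can be chosen not to vanish identically at $\tau=1$. Moreover:
\begin{enumerate}
\item[(1)] At $\tau=1$ and for generic $x$, the two roots $e^{2\pi\ii y}$ of $P_+=P_-$ correspond birationally to the two characters of $B$ with meridian traces $2\cos\pi x_i$, and $G\,(1,\gamma)^T=\Psi(y)\,(1,\gamma)^T$.
\item[(2)] If $f_1,f_2$ are the two triples containing the edge $i$, then $G(\sigma_ix)=\tau^{-2}\Delta_{f_1}\Delta_{f_2}G(x)$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{T6j}}

The proof needs Lemmas \ref{L31}, \ref{L32} and \ref{L33}.

\begin{lemma}\label{L31}
Let $\mathbf d$ be a row vector over $\mathcal H$ with $\mathbf d(x)\mathbf R(a)=0$ for all irrational $\tau$ and all admissible $a,a'$. Then $\mathbf d=0$.
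\end{lemma}

\begin{proof}
Otherwise, after division by a power of $h$, the restriction $\mathbf d_0$ to $\tau=1$ is non-zero. Take a generic real $x_0$ with all $Q_j-T_i>0$. Let $a=a'$, and let $h\to0$ with $q$ transcendental and $ha\to x_0$. A limit $\mathbf v$ of $\mathbf R(a)/|\mathbf R(a)|$ satisfies $\mathbf d_0\mathbf v=\mathbf d_0\mathbf N\mathbf v=0$ at $x_0$. So $\mathbf d_0\mathbf N$ is proportional to $\mathbf d_0$ on an open subset of $\mathbb R^6$, hence everywhere. Then $\mathbf N$ has a meromorphic eigenvalue at $\tau=1$, contradicting (B1).
\end{proof}

Let $b^\flat(z)$ be $b(z)$ with each $\{z-T_i\}!$ replaced by $\{z+1-T_i\}!$, for $\max T_i-1\leqslant z\leqslant\min Q_j$. Extend $b$ and $b^\flat$ by zero. Then
\begin{equation}\label{flat}
b(z)=P_-(hz)b^\flat(z),\qquad b(z+1)=P_+(hz)b^\flat(z).
\end{equation}
Write $u=e^{2\pi\ii\zeta}$. For $H(\zeta)$ in the span of $u^{-2},\dots,u^2$, put $[H]=\sum_zb^\flat(z)H(hz)$.

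\begin{lemma}\label{L32}
For each such $H$ with coefficients in $\mathcal K$, there is a row vector $\mathbf d_H$ over $\mathcal K$ with $[H]=\mathbf d_H\mathbf R(a)$ after clearing denominators. At $q=1$ the roots of $P_+=P_-$ correspond birationally to the two characters, and $\mathbf d_H(1,\gamma)^T=H/P_-$ at the corresponding root.
\end{lemma}

\begin{proof}
For $j=-1,0,1$ the polynomial $u^j(q^{2j}P_+-P_-)$ lies in the span of $u^{-2},\dots,u^2$, and its bracket telescopes to zero by (\ref{flat}). The three polynomials remain independent at $q=1$. So the quotient $\mathcal V$ of the span by them is a free $\mathcal K$-module of rank two, and at $q=1$ a class in $\mathcal V$ is determined by its values at the two roots. We have $[P_-]=\mathsf R(a)$ and $[H_\pm]=\mathsf R(a\pm2e_1)$, where
\begin{align*}
H_+&=s(\zeta+2h)\,s(\zeta-Q_3)\,s(\zeta+h-T_1)\,s(\zeta+h-T_2),\\
H_-&=s(\zeta-Q_1)\,s(\zeta-Q_2)\,s(\zeta+h-T_3)\,s(\zeta+h-T_4).
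\end{align*}
By Lemma \ref{L31}, $[P_-]$ and $[H_+]$ are independent over $\mathcal K$, so the bracket is injective on $\mathcal V$. Hence $N_+H_++(N_0-t_4)P_-+N_-H_-=0$ in $\mathcal V$.

At $q=1$ and at a root, $H_+H_-=P_+P_-=P_-^2$, which is generically non-zero. Thus $\lambda=H_+/P_-$ solves (\ref{quad}). That equation is irreducible, so the two roots give its two solutions. Therefore $P_-$ and $H_+$ form a basis of $\mathcal V$, and the lemma follows from (\ref{JN}).
\end{proof}

The next lemma is a summation by parts of Christoffel-Darboux type. Put
\begin{gather*}
\kappa(y,\zeta)=\cot\pi(y-\zeta)-\cot\pi(y-T_1),\\
Y(y,\zeta)=P_+(\zeta)\Psi(y+\tau)\kappa(y+\tau,\zeta+h)-P_-(\zeta)\Psi(y)\kappa(y,\zeta).
\end{gather*}
By (\ref{Psi}) the poles at $y\in\zeta+\Z$ cancel. So $Y$ is a trigonometric polynomial, lying in the span of $u^{-2},\dots,u^2$, times
$$\frac{\Psi(y)}{P_+(y)s(y-T_1)}=\pm\frac{F(y+h+\tau)}{F(y-T_1-\tau)\prod_{i\geqslant2}F(y-T_i)\prod_jF(Q_j-y-\tau)}.$$
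Its poles lie in the two sets
$$\mathcal P_l=\bigcup_i(T_i-\Lambda),\qquad\mathcal P_r=(-2h+\Lambda)\cup\bigcup_j(Q_j+\Lambda).$$
When these are disjoint, let $\Gamma$ be an upward contour, vertical near infinity, with $\mathcal P_l$ on its left and $\mathcal P_r$ on its right, and put
$$I(\zeta)=\frac1{2\ii}\int_\Gamma Y(y,\zeta)\,dy=\sum_{k=-2}^2I_k(x)u^k.$$

\begin{lemma}\label{L33}
\begin{enumerate}
\item[(1)] The integral converges, and $\Omega I_k$ extends to an element of $\mathcal H$.
\item[(2)] If $\tau$ is irrational, $a,a'$ are admissible and $\Omega(x)\neq0$, then $[I]=\mathsf R'(a')$.
\item[(3)] If $\tau=1$, $x$ is generic and $P_+(\zeta)=P_-(\zeta)$, then $I(\zeta)=P_-(\zeta)\Psi(\zeta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose $|\re y|\leqslant C(1+|x|)\leqslant|\im y|$. Since $\sum T_i=\sum Q_j$, (\ref{Sasy}) gives
$$|\Psi(y)|\leqslant\exp\big(C(1+|x|)^2+\tfrac{2\pi h}\tau|\im y|\big),$$
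while $|\kappa|\leqslant e^{C(1+|x|)-2\pi|\im y|}$ for real $\zeta$. So $\Psi\kappa$ decays exponentially. The same holds for complex $\tau$ nearby.

Locally in $(x,\tau)$, the integral is an integral over a fixed vertical line plus finitely many residues. It is thus meromorphic, with poles only on the hypersurfaces where $\mathcal P_l$ meets $\mathcal P_r$. At a generic point of such a hypersurface $\tau$ is not rational and each residue has at most a simple pole. Since $\Omega$ vanishes on these hypersurfaces, $\Omega I_k$ is holomorphic.

For real $\tau$, the sets $\mathcal P_l$ and $\mathcal P_r$ lie on horizontal half-lines. Let $d(x)$ be the minimum of $1$, the $|\im(Q_j-T_i)|$ and the $|\im T_i|$. If $d(x)>0$, we can keep $\Gamma$ at distance $d(x)/3$ from the half-lines, with length $O(1+|x|)$ apart from its two tails. Hence
$$\log|I_k(x)|\leqslant C(1+|x|)^2+C(1+|x|)\log\tfrac1{d(x)}.$$
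Fix a real vector $v$ on which none of the forms $Q_j-T_i$, $T_i$ vanishes. The mean of $\log\frac1d$ over the circle $x+e^{\ii\theta}v$ is bounded independently of $x$. The required bound follows by subharmonicity of $\log|\Omega I_k|$.

(2) Write $(z,z')$ for the point $\tau z-z'$. Then
\begin{align*}
\mathcal P_l&=\textstyle\bigcup_i\{z\leqslant T_i(a),\ z'\geqslant T_i(a')\},\\
\mathcal P_r&=\textstyle\{z\geqslant-2,\ z'\leqslant-2\}\cup\bigcup_j\{z\geqslant Q_j(a),\ z'\leqslant Q_j(a')\},
\end{align*}
and these sets are disjoint. Choose $\Gamma$ to avoid $hz+\Z$ whenever $b^\flat(z)\neq0$. By (\ref{flat}),
\begin{equation}\label{CD}
[I]=\frac1{2\ii}\sum_zb(z)\Big(\int_{\Gamma+\tau}-\int_\Gamma\Big)\Psi(y)\kappa(y,hz)\,dy.
\end{equation}
The poles of $\Psi(y)$ and of $\Psi(y)\cot\pi(y-T_1)$ lie in $\mathcal P_l\cup(\mathcal P_r+\tau)$, where the cycle $(\Gamma+\tau)-\Gamma$ has winding number zero. Let $\chi$ be the indicator function of the right side of $\Gamma$. The winding number at $(z,z')$ is $\chi(z,z')-\chi(z-1,z')$, and (\ref{CD}) is the sum of these numbers times $b(z)\Psi(\tau z-z')$.

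Let $b(z)\neq0$. If $z'$ is outside $[\max T_i(a'),\min Q_j(a')]$, then either the winding number or $\Psi(\tau z-z')$ vanishes. If $z'$ is inside, then $b(z)\Psi(\tau z-z')=b'(z')$ by (\ref{Ffac}). To check the sign, put $\nu=z-z'$ and $\mu=a-a'$. The exponent of $-1$ is
$$4\nu^2+2\nu-2\nu\sum T_i(\mu)+\tfrac12\Big(\sum T_i(\mu)^2+\sum Q_j(\mu)^2\Big),$$
which is even because $\mu\in(2\Z)^6$. For each such $z'$, the winding numbers add up over $z$ to
$$\chi(\min Q_j(a),z')-\chi(\max T_i(a)-1,z')=1.$$
So $[I]=\sum_{z'}b'(z')$.

(3) Here $I(\zeta)=\frac{P_-(\zeta)}{2\ii}\big(\int_{\Gamma+1}-\int_\Gamma\big)\Psi(y)\kappa(y,\zeta)\,dy$. As in (2), only the points of $\zeta+\Z$ contribute. Their winding numbers add up to $1$, and $\Psi$ takes the same value at all of them by (\ref{Psi}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T6j}]
Uniqueness is Lemma \ref{L31}. Put $\mathbf g=\sum_kI_k\mathbf d_{u^k}$. By Lemmas \ref{L32} and \ref{L33}, $\mathsf R'(a')=\mathbf g(x)\mathbf R(a)$ after clearing denominators. Hence
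$$G(x)=\mathbf J'(x)\begin{pmatrix}\mathbf g(x)\\ \mathbf g(x-2e_1)\end{pmatrix}$$
is a kernel, and its denominators do not vanish identically at $\tau=1$. Uniqueness and (\ref{JN}) give
\begin{equation}\label{Geq}
G(x+2\tau e_1)\mathbf N(x)=G(x),\qquad G(x-2e_1)=\mathbf N'(x)G(x).
\end{equation}
So $G$ commutes with $\mathbf N$ at $\tau=1$, and $(1,\gamma)^T$ is an eigenvector. The eigenvalue is $\mathbf g\,(1,\gamma)^T=I/P_-=\Psi$. This proves (1), and shows that $G$ is invertible.

For (2), first let $i=1$ and put $\Delta=\tau^{-2}\Delta_{f_1}\Delta_{f_2}$. By (\ref{Feq}), $\Delta(x+2\tau e_1)=\Delta(x)/\delta(x)$ and $\Delta(x-2e_1)=\delta'(x)\Delta(x)$. With (\ref{Nsym}), this shows that $\widetilde G(x)=G(\sigma_1x)/\Delta(x)$ also solves (\ref{Geq}). Thus $X=G^{-1}\widetilde G$ satisfies
$$X(x+2e_1)=X(x),\qquad X(x+2\tau e_1)=\mathbf N(x)X(x)\mathbf N(x)^{-1}.$$
The trace of $X$, and the determinant of its traceless part $X^\circ$, have the periods $2$ and $2\tau$ in $x_1$. They are therefore independent of $x_1$.

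Suppose $X^\circ\neq0$. Its leading coefficient in $h$ commutes with $\mathbf N$ at $\tau=1$, so it is a multiple of the traceless part of $\mathbf N$. Taking determinants, $\det\mathbb G$ times the square of a non-zero meromorphic function is independent of $x_1$. This contradicts (B1). Hence $X$ is a scalar independent of $x_1$, and $X=\pm1$ because $\Delta(\sigma_1x)\Delta(x)=1$.

To find the sign, take $\tau=1$ and a generic point of the fixed hyperplane $x_1=0$. There $\Delta=1$. Near this point the two values of $\gamma$ are holomorphic and $\sigma_1$-invariant. The eigenvalues $\Psi(y)$ are holomorphic and non-zero there, since $P_+$ and $P_-$ have no common root. So $X=1$.

For another edge $i$, apply a symmetry of the tetrahedron taking the edge $1$ to the edge $i$. It replaces $\gamma$ by another curve and $\mathbf R$ by a vector $\mathbf R^{(i)}$, whose kernel $G^{(i)}$ satisfies (2) for this $i$. By (B2) and Lemma \ref{L31}, $\mathbf R^{(i)}=\mathbf C\mathbf R$ for an invertible matrix $\mathbf C$ of rational functions of $A,t_1,\dots,t_6$. By uniqueness $G=\mathbf C'^{-1}G^{(i)}\mathbf C$. Since $\mathbf C$ and $\mathbf C'$ are $\sigma_i$-invariant, (2) follows.
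\end{proof}

\section{Change of level for the relative Turaev-Viro invariants}\label{S4}

\subsection{The double of a punctured manifold}\label{S41}

Let $\mathcal T$ be a simplicial triangulation of $M$ with vertex set $V$ and edge set $\mathcal E$. A lift of each vertex to the universal cover assigns to each oriented edge $e$ an element $c_e\in\pi_1(M)$. We choose $\mathcal T$ and the lifts so that:
\begin{enumerate}
\item[(T1)] There is a set $\mathcal B$ of tetrahedra, connected through faces and containing every vertex, on whose edges $c_e=1$.
\item[(T2)] There are generators of $\pi_1(M)$, each of which equals $c_e$ for $16$ pairwise disjoint edges.
\end{enumerate}
To do so, subdivide any triangulation $\mathcal T_0$ until each of its triangles contains $16$ small ones. Shrink the small tetrahedra. Fill the gaps with a prism for each small triangle, a prism for each small edge and a polyhedron for each vertex, and triangulate by pulling, without new vertices. Fix a spanning tree of the dual graph of $\mathcal T_0$. Let $\mathcal B$ consist of the shrunken tetrahedra and the prisms of all small triangles, except those lying in a triangle of $\mathcal T_0$ not crossed by the tree. Then (T1) holds, and the omitted prisms give (T2).

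Remove a ball around each vertex of $\mathcal T$, and let $W$ be the double of the result. So $W$ is the connected sum of $M$, $\overline M$ and $|V|-1$ copies of $S^2\times S^1$. We give it a doubled spin structure. The doubled edges form a link $K$, whose complement is a fundamental shadow link complement. The doubled faces cut this complement into blocks, one for each tetrahedron $s$. Identify each block with $B$, preserving orientations. The meridians of the graph are then parallel to the components $K_e$. Let $\gamma_s$ be the copy of $\gamma$ in the block $s$. For a vector $\epsilon$ with entries $\epsilon_s\in\{0,1\}$, let $\gamma^\epsilon$ be the union of the $\gamma_s$ with $\epsilon_s=1$.

Let $h=\frac2r$. For $a\in(2\Z)^{\mathcal E}$ that is $r$-admissible on every tetrahedron, put
$$w_\epsilon(a)=\prod_e\{a_e+1\}\prod_f\frac{(-1)^{T_f}\prod_{e\subset f}\{T_f-a_e\}!}{\{T_f+1\}!}\prod_{\epsilon_s=0}\mathsf R(a_s)\prod_{\epsilon_s=1}\mathsf R_\gamma(a_s).$$
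Here $T_f$ is the half sum of the colors of the face $f$, and $a_s$ is the restriction of $a$ to $s$. For other $a$ put $w_\epsilon(a)=0$. For every polynomial $p$,
\begin{equation}\label{TV}
\sum_aw_\epsilon(a)\,p\big((-q^{a_e+1}-q^{-a_e-1})_e\big)=c_r\big\langle W,\,p(K)\cup\gamma^\epsilon\big\rangle_r,
\end{equation}
where $c_r$ is a constant times fixed powers of $\sqrt r$ and $\sin\frac{2\pi}r$. For $\epsilon=0$ this is the relation between the relative Turaev-Viro invariants and the invariants of the double \cite[Theorem 1.2]{Y}. The chain-mail proof \cite{Ro,Y} only performs fusion along the faces, so it applies unchanged with links inside the blocks.

\subsection{The exact identity}

A \emph{test function} is an entire function $\varphi$ on $\C^{\mathcal E}$, even in each variable, with
\begin{equation}\label{test}
|\varphi(x)|\leqslant C\exp\big(-c|\re x|^{5/2}+C|\im x|^{5/2}\big).
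\end{equation}
Non-zero entire functions with such a bound exist \cite[Chapter IV]{GS}. By translating, multiplying by reflections and dilating, we get a test function that is non-zero at any given point.

Define a matrix, indexed by pairs of vectors $\epsilon,\eta$ as above, by
$$\mathbf G(x)=\prod_e\frac{s((x_e+h)/\tau)}{s(x_e+h)}\prod_f\Delta_f(x)\bigotimes_sG(x_s).$$
It is invariant under every reflection $\sigma_e$. Indeed, each face around $e$ lies in two tetrahedra, so the factors coming from Theorem \ref{T6j} (2) cancel those coming from $\Delta_f\mapsto\tau^2/\Delta_f$.

Multiply $\Pi$ by $\Omega$ and by denominators of the six edge factors and the four face factors, and then replace it by the product of its images under the group generated by the reflections. It still does not vanish identically at $\tau=1$. For a test function $\varphi$ put
$$\psi(x)=\varphi\big((x_e+h)_e\big)\prod_s\Pi(x_s).$$
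Then $\psi$ and the $\psi\mathbf G_{\epsilon\eta}$ are entire, invariant under all $\sigma_e$, divisible by all $\Omega(x_s)$, and satisfy (\ref{test}) uniformly in $\tau$.

\begin{theorem}\label{TTV}
Let $\tau=1+\frac2r$, and let $w'$ denote the weights at the level $r+2$. With all sums over $a,a'$ running through $(2\Z)^{\mathcal E}$,
\begin{equation}\label{level}
\sum_{a'}w'_\epsilon(a')\sum_a\psi(\tau a-a')=\sum_\eta\sum_aw_\eta(a)\sum_{a'}(\psi\mathbf G_{\epsilon\eta})(\tau a-a').
\end{equation}
\end{theorem}

\begin{proof}
We show that $\psi(x)w'_\epsilon(a')=\sum_\eta(\psi\mathbf G_{\epsilon\eta})(x)w_\eta(a)$ for each pair $a,a'$. If some $\Omega(x_s)=0$, both sides vanish. Suppose not. Since $\tau r=r+2$,
$$T_i(x)=\tau\big(T_i(a)-r\big)-\big(T_i(a')-r-2\big).$$
By the property of $\omega$, the coloring $a$ is $r$-admissible if and only if $a'$ is $(r+2)$-admissible. If neither is, both sides vanish again.

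If both are, keep $a,a'$ fixed and vary $\tau$. Both sides are continuous at $\tau=1+\frac2r$, so we may take $\tau$ irrational. Then the identity is the product of (\ref{ker}) over the tetrahedra, of (\ref{Ffac}) over the faces, and of the evident identity for the edges. For a face, the numbers $T_f(a-a')-(a_e-a_e')$ all have the parity of $T_f(a-a')$. So the four signs in (\ref{Ffac}) multiply to $(-1)^{T_f(a-a')}$, as required.
\end{proof}

\subsection{The symbol and the volume}

Let $\tau=1$. Let $\varrho$ be an $\SL$-representation of $\pi_1(W)$ whose restriction to each block is generic, and choose $x$ so that $K_e$ takes the value $-2\cos\pi x_e$ at $\varrho$. The character of the block $s$ selects a root $y_s$, and by Theorem \ref{T6j} (1)
\begin{equation}\label{Xi}
\sum_\eta\mathbf G_{\epsilon\eta}(x)\gamma^\eta=\Xi(x)\gamma^\epsilon,\qquad\text{where}\quad\Xi(x)=\prod_f\Delta_f(x)\prod_s\Psi(y_s).
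\end{equation}

\begin{lemma}\label{Lvol}
There is a sign $\varepsilon$, independent of $\varrho$, such that if $\Xi(x+\mu)$ is independent of $\mu\in(2\Z)^{\mathcal E}$, then $\log|\Xi(x)|=\frac{\varepsilon}{2\pi}\Vol(\varrho)$.
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the smooth variety of numbers $l_e=e^{\pi\ii x_e}$ together with a root for each block, all blocks being generic. It is irreducible. Indeed, by (B1) the discriminant of a block has a simple factor involving all six of its variables, and two tetrahedra share at most three edges. So no non-empty product of the discriminants is a square.

A point of $\mathcal X$ gives representations of the blocks that agree on the thrice-punctured spheres, where they have trivial centralizers in $\PSL$. They glue to a unique $\PSL$-character of $W\smallsetminus K$, and we get a function $\Vol$ on $\mathcal X$. At the point defined by $\varrho$ it equals $\Vol(\varrho)$, because the volume of a representation is unchanged by a Dehn filling through which it factors \cite{Fr}.

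Write $\Xi=\prod_jF(w_j)^{n_j}$, where the $w_j$ are linear in $x$ and the $y_s$, and put $v=-\sum_jn_jD(e^{2\pi\ii w_j})$. Define $m_e$ locally by $\log m_e=-\sum_jn_j\frac{\partial w_j}{\partial x_e}\log s(w_j)$. Then $v$ and $m_e^4$ are single-valued on $\mathcal X$. The analogous products for the $y_s$ equal $\pm1$, since $P_+=P_-$. Hence (\ref{FD}) gives
\begin{equation}\label{logXi}
\log|\Xi|=\frac v{2\pi}+\sum_e\re x_e\log|m_e|,\qquad d\log\Xi=\sum_ex_e\,d\log m_e,
\end{equation}
and consequently
$$dv=2\sum_e\big(\log|l_e|\,d\arg m_e-\log|m_e|\,d\arg l_e\big).$$
By Hodgson's formula \cite{Du,PP}, each of $\pm d\Vol$ has the same form, with $m_e$ replaced by an eigenvalue $\widetilde m_e$ of the meridian of $K_e$.

Now take $x$ real and close to $(1,\dots,1)$, and in every block take the root with $y_s$ close to $\frac74$. The representation of a block is the holonomy of the doubled hyperideal tetrahedron with dihedral angles $\pi|1-x_e|$, or its conjugate. By continuity the same alternative occurs for all blocks. On this real slice $v$ is the sum of the imaginary parts of the critical values of $U$, which is twice the total volume of the tetrahedra by \cite[Theorem 3.5]{BY}. So $v=\varepsilon\Vol$ on the slice, for a fixed sign $\varepsilon$.

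On the slice $|l_e|=1$ and the $\arg l_e$ are coordinates, so comparing differentials gives $|m_e|=|\widetilde m_e|$. Both $m_e^4$ and $\widetilde m_e^4$ are real there, as the meridian of $K_e$ is a translation along the glued edges. Hence $m_e/\widetilde m_e$ is locally constant on the slice, and therefore on a complex neighborhood of it. Since $\mathcal X$ is connected, $v=\varepsilon\Vol$ everywhere by analytic continuation.

Finally, the hypothesis and (\ref{logXi}) force $\log|m_e|=0$ for all $e$.
\end{proof}

\section{Growth rate of the Reshetikhin-Turaev invariants}\label{S5}

\subsection{The limit of the identity}

Assume from now on that $\Sk(M)$ is finitely generated. Then $\mathcal O(M)$ is finite dimensional, and $\langle M,\cdot\rangle_r$ vanishes on the torsion submodule for large $r$. Choose a homogeneous basis $\beta_1,\dots,\beta_d$ of $\Sk(M)$ modulo torsion, and put $z_r=(\langle M,\beta_i\rangle_r)_i$. By specializing the coordinates in this basis at $A=1$, we regard $z_r$ as a linear functional on $\mathcal O(M)$.

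Some framed link in $M$ yields $S^3$ by surgery. So one of its colorings by integers less than $r$ has an invariant of modulus at least $r^{-C}$. The coordinates of colored links in the basis $\beta_i$ are Laurent polynomials, so Lemma \ref{height} gives
\begin{equation}\label{low}
\|z_r\|\geqslant r^{-Cr}.
\end{equation}

Let $\mathcal O^+\subset\mathcal O(M)\otimes\mathcal O(\overline M)$ be the subalgebra spanned by products of two elements of the same degree in $\mathrm H_1(M;\Z_2)$. Its points are the pairs of characters $(\rho,\rho')$, up to a simultaneous twist by $\mathrm H^1(M;\Z_2)$. Let $Z_r$ be the restriction of $z_r\otimes\bar z_r$ to $\mathcal O^+$. Then $\|Z_r\|$ is comparable to $\|z_r\|^2$.

A representation of $\pi_1(W)$ is given by $\rho,\rho'$ and a gluing matrix $g_v\in\SL$ on the sphere around each vertex, up to the action of $\SL^2$. Let $\mathcal A\subset\mathcal O(W)$ be the subalgebra invariant under the simultaneous twists. It contains the subalgebra $\mathcal A_0$ generated by the $K_e$ and the $\gamma_s$. For a functional $\Phi$ on $\mathcal O^+$ and $p\in\mathcal A$, put
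$$\widetilde\Phi(p)=\Phi\Big(\int_{\SU^V}p(\rho,\rho',g)\,dg\Big).$$
As $\Phi$ is a finite combination of derivatives at points, $\widetilde\Phi$ extends by continuity to products of elements of $\mathcal A$ with entire functions of the $K_e$.

For a test function $\varphi$, put at $\tau=1$
$$H=\sum_{\mu\in(2\Z)^{\mathcal E}}\psi(x+\mu),\qquad H^\Xi=\sum_\eta\sum_{\mu\in(2\Z)^{\mathcal E}}(\psi\mathbf G_{0\eta})(x+\mu)\,\gamma^\eta.$$
The sums over $\mu$ are even and periodic, so they are entire functions of $K_e=-2\cos\pi x_e$.

\begin{lemma}\label{L51}
Let $(\Phi,\Phi')$ be a limit point of $(Z_r,Z_{r+2})/(\|Z_r\|+\|Z_{r+2}\|)$. Then for every test function and every $p\in\mathcal A_0$,
\begin{equation}\label{lim}
\widetilde\Phi'(pH)=\widetilde\Phi(pH^\Xi).
\end{equation}
\end{lemma}

\begin{proof}
Inserting the projector onto the trivial color at each of the spheres defines a $\Q(A)$-linear map
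$$\varpi:\Sk(W)\otimes\Q(A)\to\Sk(M)\otimes\Sk(\overline M)\otimes\Q(A).$$
Suppose $L$ meets the spheres in $m$ points. The coordinates of $\varpi(L)$ can only have poles at $0$ and at zeros of the quantum integers $[j]$ with $j\leqslant m+1$, so they are regular for $|A-1|\leqslant\frac1{m+2}$. By fusion and the sphere lemma, for $m<r-2$ the invariant $\langle W,L\rangle_r$ is the invariant of $\varpi(L)$ times $\langle S^2\times S^1\rangle_r^{|V|-1}$. At $A=1$ the projector is the average over $\SU$, so $\varpi$ is integration over $\SU^V$.

By Lemma \ref{height}, the coordinates of $\varpi(K_n\cup\gamma^\epsilon)$ at $A=A_r$ are at most $(|n|+2)^{C(|n|+2)}$ for $|n|\leqslant cr$. For fixed $n$ they converge to their values at $A=1$. Only pairs of basis elements of equal degree occur, since $K_e$ and $\gamma_s$ become null-homotopic under the folding map $W\to M$.

Now apply Poisson summation to the inner sums in (\ref{level}). They become Fourier series in the variables $q'^{a'_e+1}$ and $q^{a_e+1}$ respectively. By invariance under the reflections, they are series in Chebyshev polynomials of the eigenvalues of the $K_e$. Shifting contours and using (\ref{test}), the coefficient of index $n$ is $O(e^{-c|n|^{5/3}})$ uniformly in $\tau$, and it converges as $\tau\to1$.

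Each $|w_\epsilon(a)|$ is at most $r^{Cr}$, because the non-zero sines that occur have modulus between $\frac1r$ and $2$. So the terms with $|n|>cr$ contribute at most $r^{Cr}e^{-cr^{5/3}}$, which by (\ref{low}) is less than $\|Z_r\|$ by more than any power of $r$. To the other terms we apply (\ref{TV}) and dominated convergence. The ratio of the normalizing factors at $r$ and $r+2$ tends to $1$, and we get
$$\widetilde\Phi'(\gamma^\epsilon H)=\widetilde\Phi\Big(\sum_\eta\sum_\mu(\psi\mathbf G_{\epsilon\eta})(x+\mu)\gamma^\eta\Big).$$
Each $\gamma_s$ satisfies a monic quadratic equation over the polynomials in the $K_e$, with generically distinct roots. So (\ref{Xi}) shows that the argument on the right equals $\gamma^\epsilon H^\Xi$ modulo these equations. This is (\ref{lim}) for $p=\gamma^\epsilon$. The general case follows on multiplying $\varphi$ by polynomials in the $\cos\pi x_e$.
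\end{proof}

\begin{lemma}\label{L52}
If (\ref{lim}) holds for all $p\in\mathcal A_0$, then it holds for all $p\in\mathcal A$.
\end{lemma}

\begin{proof}
Regard $2\times2$ matrices as vectors in $\C^4$, with the bilinear form $(X,Y)=\tr(\mathrm{adj}(X)Y)$. For $c\in\pi_1(M)$ let $O_c(X)=\rho(c)X\rho'(c)^{-1}$, so that $O_c\in\mathrm{SO}(4;\C)$. For an edge $e$ from $v$ to $w$ we have $K_e=\pm(g_v,O_{c_e}g_w)$. Every element of $\mathcal A$ is an $\mathrm{SO}(4;\C)$-invariant polynomial in the $g_v$ and the $O_c$, with $c$ running over the generators in (T2). To see this, note that a monomial invariant under the twists can be made even in each pair $(\rho(c),\rho'(c))$ by multiplying it by diagonal entries of relators.

Let $\mathcal A_1\subset\mathcal A_0$ be generated by the $K_e$ and $\gamma_s$ of the tetrahedra in $\mathcal B$. Its elements depend on $g$ alone, and its generators are real on $\SU^V$. Its fraction field is the field of all invariant rational functions of $g$. Indeed, as we move through $\mathcal B$, each new vector is determined rationally by its products with the three vectors of a face and by the determinant of the four.

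Express $O_c$ in the basis given by one tetrahedron of $\mathcal B$. The $16$ edges in (T2) give $16$ linear equations for its entries, over this field. They are independent, because their $32$ endpoints vary independently. It follows that for every $p\in\mathcal A$ there is a non-zero $d\in\mathcal A_1$ with $dp\in\mathcal A_0$.

Fix $p$ and $d$. For $g\in\SU^V$, average $pH$ and $pH^\Xi$ over the $\SU^2$-orbit of $g$, apply $\Phi'$ and $\Phi$ respectively, and let $f(g)$ be the difference. This is a continuous invariant function. By hypothesis $\int f\,d\,p_1\,dg=0$ for all $p_1\in\mathcal A_1$. The generators of $\mathcal A_1$ are real and separate the orbits outside a null set, so by the Stone-Weierstrass theorem $\mathcal A_1$ is dense among the invariant $L^2$-functions. Hence $fd=0$, so $f=0$. Integrating $f$ gives (\ref{lim}).
\end{proof}

\begin{lemma}\label{L53}
There is an element $\xi\in\mathcal O^+$ such that $Z_{r+2}=\xi Z_r+o(\|Z_r\|)$ and, at every point,
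$$\log|\xi(\rho,\rho')|=\frac\varepsilon{2\pi}\big(\Vol(\rho)-\Vol(\rho')\big).$$
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the set of pairs $(\Phi,\Phi')$ that satisfy (\ref{lim}) for all test functions and all $p\in\mathcal A$. It is an $\mathcal O^+$-module. Let $\mathrm{ev}$ be evaluation at a point $(\rho,\rho')$, with $\rho,\rho'$ completely reducible. We claim that if $(k\,\mathrm{ev},k'\mathrm{ev})\in\mathcal G$, then
\begin{equation}\label{claim}
|k'|=|k|\,e^{\frac\varepsilon{2\pi}(\Vol(\rho)-\Vol(\rho'))}.
\end{equation}

The orbit of $(\rho,\rho')$ under conjugations and simultaneous twists is closed, and its stabilizer is reductive. So the functions $p(\rho,\rho',\cdot)$ with $p\in\mathcal A$ are all the regular functions of $g$ that are invariant under the stabilizer. The integral, $H$ and $H^\Xi$ are invariant too. Hence $k'H-kH^\Xi$ integrates to zero against every regular function of $g$, and so it vanishes on $\SU^V$.

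The four vertices of a tetrahedron are distinct. So as $g$ varies in $\SL^V$, each block takes every character, whatever $\rho$ and $\rho'$ are. Therefore, for almost every $g\in\SU^V$, all blocks are generic, no $x_e$ is an integer, and $\prod_s\Pi(x_s+\mu_s)\neq0$ for all $\mu$. Fix such a $g$. By (\ref{Xi}), for every test function,
$$\sum_\mu\varphi(x+\mu)\prod_s\Pi(x_s+\mu_s)\,\big(k'-k\,\Xi(x+\mu)\big)=0.$$
To isolate one term $\mu$, multiply a test function that is non-zero at $x+\mu$ by the entire function
$$X\mapsto\prod_e\frac{\cos\pi X_e-\cos\pi x_e}{X_e^2-(x_e+\mu_e)^2}.$$
We get $k'=k\,\Xi(x+\mu)$ for every $\mu$. The representation of $\pi_1(W)$ has volume $\Vol(\rho)-\Vol(\rho')$, so (\ref{claim}) follows from Lemma \ref{Lvol}.

A submodule of $(\mathcal O^+)^*$ contains the evaluation at each point of its support. So by (\ref{claim}), $(0,\Phi')\in\mathcal G$ implies $\Phi'=0$. Thus $\mathcal G$ is the graph of a homomorphism from a submodule $\mathcal D$ to $(\mathcal O^+)^*$. The module $(\mathcal O^+)^*$ is injective with endomorphism ring $\mathcal O^+$, so this homomorphism is multiplication by some $\xi\in\mathcal O^+$. By (\ref{claim}), $\xi$ has the stated modulus on the support of $\mathcal D$, and at the other points we may choose it freely. By Lemmas \ref{L51} and \ref{L52}, every limit point of the normalized pairs $(Z_r,Z_{r+2})$ lies on the graph of $\xi$. This gives the asymptotic relation.
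\end{proof}

\subsection{Proofs of Theorems \ref{main1} and \ref{main2}}

\begin{proof}[Proof of Theorem \ref{main1}]
By Lemma \ref{L53}, the non-zero vectors $Z_r$ satisfy a recurrence of Poincar\'e type, and we argue as in \cite{Co}. Split $Z_r=Z_r^++Z_r^-$ at a gap between two values of $|\xi|$. In a suitable norm, $\xi$ increases the ratio $\|Z_r^+\|/\|Z_r^-\|$ by a fixed factor greater than $1$. The error is $o(\|Z_r\|)$, so this ratio tends to $0$ or to $\infty$. Considering all gaps, we find one value $\lambda$ of $|\xi|$ such that the part of $Z_r$ supported where $|\xi|\neq\lambda$ is $o(\|Z_r\|)$. It follows that $\frac2r\log\|Z_r\|\to\log\lambda$.

Let $z$ be a limit point of $z_r/\|z_r\|$, and let $\rho$ be in its support. There is a homogeneous $p\in\mathcal O(M)$, supported at the twists of $\rho$, with $z(p)\neq0$. Then $p\otimes\bar p\in\mathcal O^+$ and $(z\otimes\bar z)(p\otimes\bar p)=|z(p)|^2\neq0$. So $|\xi|=\lambda$ at a pair consisting of a twist of $\rho$ and a twist of $\bar\rho$, which means that $\log\lambda=\frac\varepsilon\pi\Vol(\rho)$. Hence
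\begin{equation}\label{rate}
\lim_{r\to\infty}\frac{4\pi}r\log\|z_r\|=\varepsilon\Vol(\rho).
\end{equation}
The right side is the volume of $\rho$ or of $\bar\rho$. Finally, $\|z_r\|$ and $\max_i|\RT_r(M,L_i)|$ agree up to factors polynomial in $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
For a fixed link we have $|\langle M,L\rangle_r|\leqslant C\|z_r\|$. So (1) follows from (\ref{rate}) and $|\Vol(\rho)|\leqslant\Vol(M)$.

In the situation of (2), the limit in (\ref{rate}) is $\Vol(M)$. Equation (\ref{rate}) holds for every character in the support of every limit point $z$. By volume rigidity and $\mathrm H^1(M;\Z_2)=0$, there is only one character $\rho_0$ with $\varepsilon\Vol(\rho_0)=\Vol(M)$. By Weil's infinitesimal rigidity it is a reduced point. So each $z$ is a non-zero multiple of the evaluation at $\rho_0$. Therefore $|\langle M,\emptyset\rangle_r|$ is comparable to $\|z_r\|$, and $\langle M,L\rangle_r/\langle M,\emptyset\rangle_r$ tends to the value of $L$ at $\rho_0$.
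\end{proof}

\subsection{Proof of Corollary \ref{cor1}}

We show that the skein module of the surgered manifold is finitely generated; for this we may extend scalars to $\C$. By L\^e \cite{Le}, the skein module of a two-bridge knot exterior is generated over the polynomials in the meridian by a finite set. Let $\mathcal F_d$ be the $\C[A^{\pm1}]$-span of the products of this set with the powers of the meridian of degree at most $d$.

Let $(m,l)$ denote the Frohman-Gelca basis of the skein algebra of the torus, with $(1,0)$ the meridian and $(0,1)$ the longitude. The product $(m,l)(m',l')$ is a combination of $(m+m',l+l')$ and $(m-m',l-l')$ with powers of $A$ as coefficients \cite{FG}. Choose $C$ so that $(0,1)$ and $(\pm1,1)$ map $\mathcal F_0$ into $\mathcal F_C$. The product formula gives in turn
$$(m,1)\mathcal F_0\subset\mathcal F_{|m|+C},\qquad(0,1)\mathcal F_d\subset\mathcal F_{d+C},\qquad(m,l)\mathcal F_0\subset\mathcal F_{|m|+C|l|}.$$

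Consider the surgery along $(m_0,l_0)$ with $m_0>C|l_0|$. In the filled manifold, adding an outermost copy of this curve multiplies a skein by $-A^2-A^{-2}$. Apply this to $(m-m_0,-l_0)\mathcal F_0$ for $m\geqslant2m_0$. It shows that the image of $(m,0)\mathcal F_0$ lies in the image of
$$(m-m_0,-l_0)\mathcal F_0+(m-2m_0,-2l_0)\mathcal F_0\subset\mathcal F_{m-1}.$$
Since $(m,0)$ is a monic polynomial of degree $m$ in the meridian, $\mathcal F_{2m_0}$ generates the skein module of the filled manifold. \qed

\begin{thebibliography}{99}
\small
\bibitem{Ba} J. Barrett, \emph{Skein spaces and spin structures}, Math. Proc. Cambridge Philos. Soc. 126 (1999).
\bibitem{Be} G. Belletti, \emph{An equivalent condition for $q$-holonomicity}, arXiv:2512.10837.
\bibitem{BY} G. Belletti and T. Yang, \emph{Discrete Fourier transforms, quantum $6j$-symbols and deeply truncated tetrahedra}, arXiv:2009.03684.
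\bibitem{BHMV} C. Blanchet, N. Habegger, G. Masbaum and P. Vogel, \emph{Three-manifold invariants derived from the Kauffman bracket}, Topology 31 (1992).
\bibitem{Bu} D. Bullock, \emph{Rings of $SL_2(\C)$-characters and the Kauffman bracket skein module}, Comment. Math. Helv. 72 (1997).
\bibitem{CY} Q. Chen and T. Yang, \emph{Volume conjectures for the Reshetikhin-Turaev and the Turaev-Viro invariants}, Quantum Topol. 9 (2018).
\bibitem{CZ} Q. Chen and S. Zhu, \emph{On the asymptotic expansion of various quantum invariants III}, arXiv:2410.14661.
\bibitem{Co} C. Coffman, \emph{Asymptotic behavior of solutions of ordinary difference equations}, Trans. Amer. Math. Soc. 110 (1964).
\bibitem{DK} R. Detcherry and E. Kalfagianni, \emph{Gromov norm and Turaev-Viro invariants of $3$-manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem{DKS1} R. Detcherry, E. Kalfagianni and A. Sikora, \emph{Kauffman bracket skein modules of small $3$-manifolds}, arXiv:2305.16188.
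\bibitem{DKS2} R. Detcherry, E. Kalfagianni and A. Sikora, \emph{Skein modules and character varieties of Seifert manifolds}, arXiv:2405.18557.
\bibitem{Du} N. Dunfield, \emph{Cyclic surgery, degrees of maps of character curves, and volume rigidity for hyperbolic manifolds}, Invent. Math. 136 (1999).
\bibitem{Fr} S. Francaviglia, \emph{Hyperbolic volume of representations of fundamental groups of cusped $3$-manifolds}, arXiv:math/0305275.
\bibitem{FG} C. Frohman and R. Gelca, \emph{Skein modules and the noncommutative torus}, Trans. Amer. Math. Soc. 352 (2000).
\bibitem{GK} S. Garoufalidis and R. Kashaev, \emph{Evaluation of state integrals at rational points}, Commun. Number Theory Phys. 9 (2015).
\bibitem{GL} S. Garoufalidis and T. L\^e, \emph{A survey of $q$-holonomic functions}, Enseign. Math. 62 (2016).
\bibitem{GW} S. Garoufalidis and C. Wheeler, \emph{Modular $q$-holonomic modules}, arXiv:2203.17029.
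\bibitem{GZ} S. Garoufalidis and D. Zagier, \emph{Knots, perturbative series and quantum modularity}, SIGMA 20 (2024).
\bibitem{GS} I. Gelfand and G. Shilov, \emph{Generalized Functions, Vol. 2}, Academic Press, 1968.
\bibitem{KMW} E. Kalfagianni, S. Marasinghe and K. H. Wong, \emph{Asymptotics of Turaev-Viro invariants and $\mathrm{PSL}_2(\C)$-representation volumes}, arXiv:2612.03121.
\bibitem{KL} L. Kauffman and S. Lins, \emph{Temperley-Lieb Recoupling Theory and Invariants of $3$-Manifolds}, Princeton University Press, 1994.
\bibitem{Le} T. L\^e, \emph{The colored Jones polynomial and the $A$-polynomial of knots}, Adv. Math. 207 (2006).
\bibitem{LMSWY} T. Liu, S. Ming, X. Sun, B. Wu and T. Yang, \emph{Turaev-Viro invariant from the modular double of $\mathrm U_q\mathfrak{sl}(2;\mathbb R)$}, arXiv:2508.05120.
\bibitem{MP} J. March\'e and T. Paul, \emph{Toeplitz operators in TQFT via skein theory}, arXiv:1108.0629.
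\bibitem{MWYY} Y. Meng, B. Wu, T. Yang and Y. Yang, \emph{On the Volume Conjectures for Dehn-filled $3$-manifolds along fundamental shadow link complements with big volume}, arXiv:2611.08517.
\bibitem{O} T. Ohtsuki, \emph{On the asymptotic expansion of the quantum $SU(2)$ invariant at $q=\exp(4\pi\ii/N)$ for closed hyperbolic $3$-manifolds obtained by integral surgery along the figure-eight knot}, Algebr. Geom. Topol. 18 (2018).
\bibitem{PP} W. Pitsch and J. Porti, \emph{Volumes of $\mathrm{SL}_n(\C)$-representations of hyperbolic $3$-manifolds}, arXiv:1704.01321.
\bibitem{PS} J. Przytycki and A. Sikora, \emph{On skein algebras and $Sl_2(\C)$-character varieties}, Topology 39 (2000).
\bibitem{Ro} J. Roberts, \emph{Skein theory and Turaev-Viro invariants}, Topology 34 (1995).
\bibitem{Ru} S. Ruijsenaars, \emph{First order analytic difference equations and integrable quantum systems}, J. Math. Phys. 38 (1997).
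\bibitem{Sh} C. Shen, \emph{The Chen-Yang volume conjecture for long integral fillings of fundamental shadow links}, arXiv:2609.11839.
\bibitem{Wi} E. Witten, \emph{Analytic continuation of Chern-Simons theory}, arXiv:1001.2933.
\bibitem{WY0} K. H. Wong and T. Yang, \emph{On the Volume Conjecture for hyperbolic Dehn-filled $3$-manifolds along the figure-eight knot}, arXiv:2003.10053.
\bibitem{WY} K. H. Wong and T. Yang, \emph{Computation of leading coefficients in asymptotics of relative quantum invariants}, arXiv:2103.15056.
\bibitem{Y} T. Yang, \emph{A relative version of the Turaev-Viro invariants and the volume of hyperbolic polyhedral $3$-manifolds}, arXiv:2009.04813.
\end{thebibliography}

\end{document}
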